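\documentclass[a4paper,12pt,reqno]{extarticle}
\usepackage{amsmath,amssymb,amsthm,geometry,times}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T^2}
\renewcommand{\S}{\mathbb S^2}
\renewcommand{\d}{\,\mathrm d}
\newcommand{\kk}{\mathbf k}
\newcommand{\ft}{\mathfrak t}
\newcommand{\la}{\lessapprox}
\newcommand{\cR}{\mathcal R}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\stp}[1]{\par\smallskip\noindent\textit{#1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}

\title{Noise prevents blow-up for the two-dimensional Stochastic Harmonic Map Flow}
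\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
{\small\noindent\textit{Keywords---} Stochastic partial differential equation - Harmonic maps - Regularization by noise\\
\textit{Mathematics Subject Classification---} 60H15, 60H50, 58E20, 35B44}

\begin{abstract}
We prove that the Stochastic Harmonic Map Flow from the two-dimensional torus to the sphere almost surely develops no singularity in finite time. This holds for every initial datum of finite energy and every smooth isotropic noise whose spatial gradient has nowhere vanishing variance, however weak. No assumption is made on symmetry, or on the number, degrees and orientations of the bubbles. For such noises, this confirms the regularization by noise conjectured by A.\ Hocquet.
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Motivations}
This paper deals with the global regularity of the solution $u$, with values in the unit sphere $\S\subset\R^3$, of the Stratonovich equation
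\begin{equation}\label{SPDE}
\d u=(\Delta u+u|\nabla u|^2)\d t+u\times\circ\d W\quad\text{on }\T,\qquad u(0)=u_0\in H^1 .
\end{equation}
It is an overdamped model for a thin ferromagnet at positive temperature. A.~Hocquet \cite{H1} constructed the counterpart of the deterministic solution of M.~Struwe \cite{St}. This solution is strong between finitely many random times, at which energy concentrates at finitely many points and is lost. He asked whether such times occur, and expected that they do not. We show that they do not.

\paragraph{Blow-up and its instability}
For $W=0$, finite-time blow-up was discovered by Chang, Ding and Ye \cite{CDY} in the corotational class. Its rate was predicted in \cite{BHK}, and solutions with this rate, stable within the class, were built in \cite{RS}. A noise which preserves the class produces blow-up with positive probability \cite{H2}.

Without symmetry the bubble can rotate, and blow-up is expected to have codimension one. This was conjectured by van den Berg and Williams \cite{BW} and by Rapha\"el and Schweyer \cite{RS}; see \cite{MRR} for Schr\"odinger maps. D\'avila, del Pino and Wei \cite{DPW} constructed non-symmetric singular solutions which persist in codimension one. These works concern particular solutions, and leave open the existence of other, stable, singularities. In the stochastic theory, including the pathwise one of \cite{GJM}, bubbling has remained a possibility.

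\paragraph{Bubble trees}
A general singularity may contain holomorphic and antiholomorphic bubbles of any degree, at unrelated scales. Topping \cite{T1,T2} introduced the separate estimates for the two orientations, and the use of the Hopf differential to measure their interaction. Building on this, Waldron \cite{W1,W2} proved \L ojasiewicz inequalities for arbitrary trees, and continuity of the limit at a singular time. For almost holomorphic flows, the concentration radius is known to be $o(T-t)$ \cite{SW,HLS}. Our Section \ref{sec:static} contains local versions of the estimates of Topping and Waldron and follows their strategy. We prove them because we need different error terms.

\paragraph{The effect of the noise}
Outside a small bubble of degree one, the solution reads $p/z+a\bar z+\dots$ in a stereographic coordinate, and $|p|$ is the size of the bubble. Formally $\dot p$ is a positive multiple of $a$, with a logarithmic factor and a memory term \cite{BHK,BW,DPW}. The noise makes $a$ behave like a planar Brownian motion, whose time integral does not hit a given point.

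However, in a time $\delta$ the noise displaces $p$ only by about $\delta^{3/2}$, whereas $|p|$ may be about $\delta$. The equation for $p$ has to be justified to this precision at an \emph{arbitrary} singularity. Our main tool is a virial functional, related to the angular momentum of \cite{PT}. It is almost conserved, it vanishes at blow-up, and it controls the distance to a single bubble of degree one.

\subsection{Notation and settings}
We take $W(t,x)=\sum_l\phi_l(x)W_l(t)$, where the $W_l$ are independent standard $(\mathcal F_t)$-Brownian motions in $\R^3$ and the $\phi_l$ are real functions. We assume
\begin{equation}\label{noise}
\sum_l|\phi_l|_{H^k}^2<\infty\quad\text{for all }k,\qquad\quad \sum_l|\nabla\phi_l(x)|^2>0\quad\text{for all }x\in\T .
\end{equation}

We write $z=x_1+ix_2=se^{i\theta}$. The disc of radius $s$ is $B_s$, and $\|\cdot\|_s$ is the $L^2$ norm on $A_s=\{s/2<|x|<2s\}$. The radial cut-off $\chi_s=\chi_1(\cdot/s)$ is the square of a smooth function, equals $1$ on $B_{s/2}$ and vanishes outside $B_s$. The angular mean of $g$ is $g^0$, and $g^\perp=g-g^0$. The letters $c,C$ denote small and large positive constants. When a scale $\delta\to0$ is involved, $X\la Y$ means $X\le\delta^{-o(1)}Y$.

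For a map $v$ into $\S$, let $\tau=\tau_v=\Delta v+v|\nabla v|^2$ and $e=|\nabla v|^2/2$. Tangent planes are complex lines, with $i=v\times$. We set
\[
f_\pm=\tfrac12(\partial_1v\mp v\times\partial_2v),\qquad\Phi=f_+\overline{f_-}.
\]
Then $e=|f_+|^2+|f_-|^2$, the Jacobian is $|f_+|^2-|f_-|^2$, and $\tau=4\bar Df_+=4Df_-$, where $D,\bar D$ are the covariant versions of $\partial,\bar\partial$. In particular the Hopf differential satisfies $|\bar\partial\Phi|\lesssim|\tau||\nabla v|$.

\subsection{Main result}
By \cite{H1}, equation \eqref{SPDE} has a unique solution in $C([0,T);H^1)\cap L^2_{\rm loc}([0,T);H^2)$, up to a maximal stopping time $T>0$. On $\{T<\infty\}$ the energy concentrates, as $t\nearrow T$, on a finite nonempty set.

\begin{theorem}\label{main}
Assume \eqref{noise}. For every $u_0\in H^1(\T;\S)$ we have $\mathbb P(T=\infty)=1$. Thus, almost surely, the Struwe solution has no singular time, and $u(t)$ is smooth for all $t>0$.
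\end{theorem}

\begin{remark}
The noise $W=\eta(W_1\cos x_1+W_2\sin x_1)$ is allowed for every $\eta>0$. If instead the $\phi_l$ are constant, then $u$ is a random rotation of the deterministic flow. We do not treat noise that is only $H^1$ in space, nor the gyromagnetic term, and we make no claim about generic data for $W=0$.
\end{remark}

\paragraph{Outline of the paper}
Section \ref{sec:prelim} reduces \eqref{SPDE} to a forced deterministic flow and collects estimates at fixed time. In Section \ref{sec:proof} we assume $T<\infty$ and introduce the exponent $\beta$ such that the concentration radius is at most $(T-t)^{\beta-o(1)}$. Step~1 shows that $\beta\ge1$. Step~2 shows that if $\beta>1$, one component of the outer gradient vanishes. Steps 3--5 derive and analyse the equation for $p$, and exclude $1<\beta<3/2$. In Step~6 the cases $\beta=1$, $\beta=3/2$ and $\beta>3/2$ are shown to have probability zero.

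\section{Preliminaries}\label{sec:prelim}
\subsection{Reduction to a forced flow}
We use the Doss--Sussmann transformation, as in \cite{GLT,GJM}. Let $\cR(t,x)\in SO(3)$ solve $\d(\cR y)=(\cR y)\times\circ\d W$ for $y\in\R^3$, with $\cR(0)=\mathrm{id}$. It is an It\^o process in every $H^k$, so it has L\'evy's modulus of continuity in every $C^k$. The map $\bar u=\cR^{-1}u$ solves
\begin{equation}\label{DS}
\partial_t\bar u=\cR^{-1}\tau_{\cR\bar u}=\tau_{\bar u}+O(1+|\nabla\bar u|).
\end{equation}
Hence $u(t)$ is smooth for $0<t<T$. On $\{T<\infty\}$, the energy is bounded by a random constant $\Lambda$ and $\tau_u\in L^2([0,T]\times\T)$. Unless stated otherwise, constants may depend on the path. We fix a concentration point and take it as the origin.

Let $\hat\cR=\cR(t,0)^{-1}\cR=\mathrm{id}+x\cdot K(t)+O(|x|^2)$ and $\hat u=\hat\cR\bar u$. Denote by $g^\sharp(t,x)$ a smooth average of $g(\cdot,x)$ over $[t-|x|^2,t]$. Let $G$ be the rotation closest to $\hat\cR^\sharp$, and let $v=G\bar u$. With $H=\hat\cR G^{-1}$ we have $\hat u=Hv$ and
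\[
|\partial_tG|+\sum_{i\le2}|x|^{i-2}|\nabla^i(H-\mathrm{id})|\lesssim|\log|x||^{1/2}.
\]
Since $v_t=G_tG^{-1}v+H^{-1}\tau_{Hv}$, near the origin
\begin{equation}\label{forced}
v_t=\tau_v+F,\qquad |F|\lesssim|\log|x||^{1/2}(1+|x||\nabla v|).
\end{equation}
Expanding $G$ and $H$ to first order in $x$ gives, for any fixed $\kk\in\S$,
\begin{equation}\label{Fexp}
F=(\partial_t-\Delta)(x\cdot K^\sharp\kk)+O\big(|\log|x||^{1/2}(|x|+|v-\kk|+|x||\nabla v|)\big).
\end{equation}
For a cut-off $\chi$ we have the local energy identities
\begin{equation}\label{energy}
\frac{\mathrm d}{\mathrm dt}\!\int\!\chi e=-\!\int\!(\chi\tau+\nabla\chi\cdot\nabla v)\cdot v_t,\qquad
\frac{\mathrm d}{\mathrm dt}\!\int\!\chi|f_-|^2=-\!\int\!\big(\tfrac12\chi\tau+2(\partial\chi)f_-\big)\cdot v_t,
\end{equation}
and $|\int(\nabla\chi\cdot\nabla v)\cdot\tau|\lesssim\int|\partial_z^2\chi||\Phi|$. We fix a small $\epsilon_0$. On regions of energy $\lesssim\epsilon_0$ we use freely the parabolic $W^{2,1}_q$ estimates \cite{St}, and the interior $H^1$ estimates of $\nabla v$ and $f_\pm$ by their own $L^2$ norms and that of $\tau$; see \cite{DT} and \cite[Lemma 3.1]{W1}.

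\subsection{Estimates at fixed time}\label{sec:static}
Our standing assumption is the following.
\begin{quote}
(S) $v\in H^2(B_{2\rho};\S)$ has energy at most $\Lambda$, $r\le\rho/16$, and $\|\nabla v\|_s^2\le\epsilon_0$ for $r/16\le s\le\rho$. Moreover $\tau=\tau_1+\tau_2$, with $|\tau_1|_{L^2}\le\ft$ and $|\tau_2|_{L^2(B_s)}\le\gamma s$ for $s\ge r/16$.
\end{quote}
Except in Step 2 we shall take $\gamma=0$ and $\ft=|\tau|_{L^2(B_{2\rho})}$. Put
\begin{gather*}
N_\pm=\rho^{-1}\|f_\pm\|_\rho+\ft\sqrt{\log(\rho/r)}+\gamma\rho,\qquad N=N_++N_-,\\
h=\ft+\gamma r+rN_+N_-,\qquad\kappa=\|\nabla v\|_r,\qquad m=\min_\pm\|f_\pm\|_r .
\end{gather*}
The sign achieving $m$ is called \emph{minor}, and $N_m$ is the corresponding $N_\pm$. The change $v\to-v$ exchanges the signs.

\begin{lemma}\label{neck}
For $r\le s'\le s\le\rho$,
\begin{gather}
\|f_\pm\|_s\lesssim\frac{s'}s\|f_\pm\|_{s'}+\frac s\rho\|f_\pm\|_\rho+s\big(\ft\sqrt{\log(2\rho/s)}+\gamma\rho\big),\label{eq:neck}\\
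\Big|\int\chi_s\Delta v\Big|\lesssim s|\tau|_{L^2(B_s)}+\|\nabla v\|_s^2,\qquad\quad|\Phi|_{L^{2,\infty}(B_{4r})}\lesssim h.\label{flux}
\end{gather}
\end{lemma}
\begin{proof}
The current $j_-=(v\times f_-,f_-)=\frac12(v\times\nabla v+\nabla^\perp v)$ satisfies
\[
\operatorname{div}j_-=\tfrac12v\times\tau,\qquad\operatorname{curl}j_-=\tfrac12\tau-2|f_-|^2v,
\]
and similarly for $j_+$. Viewed as a $\mathbb C^3$-valued function, it has $|\partial j_-|\lesssim|\tau|+|f_-|^2$. Its flux through circles of radius $\asymp s$ is $O(s|\tau|_{L^2(B_{2s})})$. Its angular component is $-v\times$ its radial component. So the averaged circulation obeys the same bound, up to $\|\nabla v\|_s\|f_-\|_s$. The same argument for $v\times\nabla v$ gives the first bound in \eqref{flux}.

Apply Cauchy's formula between the radii $s'$ and $\rho$. Subtract the term in $1/\bar z$ produced by the sources inside $B_s$, which we have just estimated. If $b_s$ denotes the right side of \eqref{eq:neck}, we get
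\[
\|f_-\|_s\lesssim b_s+\sum_{\sigma\text{ dyadic}}\min\Big(\frac s\sigma,\frac\sigma s\Big)\epsilon_\sigma\|f_-\|_\sigma ,
\]
where $\epsilon_\sigma$ is $\sigma|\tau|_{L^2}$ plus the norm of $\nabla v$ on the annuli next to $A_\sigma$. Suppose $\rho|\tau|_{L^2}\le\epsilon_0$. Absorbing the sum with the kernel replaced by its square root, for both signs, shows that $\sum\epsilon_\sigma$ is small. Since $\min(s/\sigma,\sigma/s)b_\sigma\lesssim b_s$, the sum can then be absorbed as it stands. Otherwise replace $\rho$ by $\epsilon_0/|\tau|_{L^2}$, beyond which \eqref{eq:neck} is trivial.

The bound on $\Phi$ is Cauchy's formula on $B_\rho$. The boundary term is $O(N_+N_-)$. By \eqref{eq:neck}, the part of $\tau_2$ outside $B_{8r}$ contributes $O(\gamma(1+\rho N))$. The remaining source has mass $O(\ft+\gamma r)$.
\end{proof}

The next lemma says that $f_\pm$ behave in measure like polynomials of bounded degree.

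\begin{lemma}\label{remez}
For each disc $Q\subset B_{\rho/2}$ of radius $s$ there are $c_\pm\ge0$ such that, for $0<\vartheta<1/2$, outside a subset of $Q$ of relative measure $\vartheta$,
\[
\vartheta^Cc_\pm-\vartheta^{-C}N_\pm\le|f_\pm|\le\vartheta^{-C}(c_\pm+N_\pm).
\]
If $Q'$ is a disc of radius $\gtrsim s$ whose double lies in $Q$ and has energy $\lesssim\epsilon_0$, then $|f_\pm|_{L^2(Q')}\lesssim s(c_\pm+N_\pm)$.
\end{lemma}
\begin{proof}
Rescale $Q$ to the unit disc. The curvature of $v^*T\S$ is the Jacobian. In a suitable unitary frame we therefore have $\bar\partial(e^{-\omega}f_+)=e^{-\omega}\tau/4$, where $\omega(z)=\int\log\frac{|z-y|}{1+|y|}\d\mu(y)$ and $|\mu|(\mathbb C)\le\Lambda$.

In the chordal metric, let $\sigma(z)$ be the radius of the ball centred at $z$ which has $|\mu|$-mass $\epsilon_0$, truncated at $1$. Select disjoint balls of this type greedily, by increasing radius. This gives a set $\mathcal Z$ of bounded cardinality with $\dist(z,\mathcal Z)\le2\sigma(z)$. Let $\Pi(z)=\prod_{y\in\mathcal Z}\big(\frac{z-y}{1+|y|}\big)^{n}$ with $n\ge\Lambda$. This polynomial compensates the factor $\sigma(z)^{-\Lambda}$ in $e^{-\omega}$ due to the mass outside the ball at $z$. The mass inside is small and is handled by Jensen's inequality. So $(1+|z|)^{-C}\Pi e^{-\omega}$ is bounded in $L^2(\mathbb C)$.

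Now apply Cauchy's formula to $\chi_{2\rho}\Pi e^{-\omega}f_+$. For sources outside $2Q$, subtract from the kernel its Taylor polynomial of a large fixed degree. On $Q$ we obtain $\Pi e^{-\omega}f_+=\Pi_1+O_{L^1}(N_+)$, where $\Pi_1$ is a polynomial of bounded degree. Let $c_+$ be its norm. The functions $\omega$, $\log|\Pi|$ and $\log|\Pi_1/c_+|$ are uniformly exponentially integrable on $Q$, and the first claim follows.

On $2Q'$ the curvature is small. The same gauge, built from the local curvature alone, gives $|f_\pm|_{L^2(Q')}\lesssim|f_\pm|_{L^c(2Q')}+|\tau|_{L^2(2Q')}$ for any small $c>0$. This proves the second claim.
\end{proof}

Recall that $|\Phi|=|f_+||f_-|$ and $\int_E|\Phi|\lesssim|E|^{1/2}|\Phi|_{L^{2,\infty}}$. Lemma \ref{remez} therefore gives, for $R\ge2$ and $s\le\rho/8$,
\begin{gather}
m\kappa\lesssim r(h+\kappa N_m)+r^2N^2,\qquad m\lesssim rN+rh/\kappa,\qquad m^2\lesssim rh+r^2N^2,\label{product}\\
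\int_{B_s}\min_\pm|f_\pm|^2\lesssim R^{-1/2}s|\Phi|_{L^{2,\infty}(B_s)}+R^C\big(\min_\pm\|f_\pm\|_s^2+s^2N^2\big).\label{saving}
\end{gather}

\begin{lemma}\label{response}
Suppose that the mean of $j_+$ on $A_\rho$ has modulus at least $c_0N$, and that $\ft\sqrt{\log(\rho/r)}+\gamma\rho+\rho N^2\le\eta N$, where $\eta=\eta(c_0,\Lambda)$ is small. Then $\|f_-\|_r\lesssim h/N$.
\end{lemma}
\begin{proof}
We claim that $|f_+|\gtrsim N$ on a fixed fraction of $A_r$. If $\|f_+\|_r\ge CrN$, this is Lemma \ref{remez}. Otherwise $\|f_+\|_s\lesssim sN$ for all $s\ge r$. Between $A_\rho$ and $A_r$ the mean of $j_+$ then changes by $\int(|\tau|+|f_+|^2)/|x|\lesssim\eta N$, and the claim follows again. Lemma \ref{remez} for $f_-$ now gives $rN(\|f_-\|_r-CrN_-)\lesssim\int_{A_r}|\Phi|\lesssim rh$.
\end{proof}

Define the quantization defects
\[
\cQ_\pm(s)=\dist\Big(\int\chi_s|f_\pm|^2,4\pi\mathbb Z\Big)+\Big|\int\chi_sv|f_\pm|^2\Big|.
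\]
The isoperimetric inequality on circles and Stokes' formula give
\begin{equation}\label{switch}
|\cQ_+(s)-\cQ_-(s)|\le C_0(\|f_+\|_s^2+\|f_-\|_s^2).
\end{equation}

\begin{lemma}\label{quant}
If $s\le\rho/8$ and $B_{4s}\setminus B_{s/4}$ has energy $\lesssim\epsilon_0$, then
\[
\cQ_\pm(s)\lesssim\int_{B_s}\min(|f_+|,|f_-|)^2+\|f_\pm\|_s^2+s^2N^2 .
\]
\end{lemma}
\begin{proof}
The greedy selection gives a set $\mathcal Z\subset\bar B_{s/4}$ of bounded cardinality such that the discs of centre $y\in B_{2s}$ and radius $\dist(y,\mathcal Z)/8$ have energy $\lesssim\epsilon_0$. Call a disc $B$ of centre $y$ and radius $\sigma$ admissible if $\mathcal Z$ misses $\{\sigma/4<|x-y|<4\sigma\}$. For such a disc, choose $\sigma'\in[c\sigma,\sigma/100]$ such that no distance between points of $\mathcal Z$ lies in $[\sigma'/4,8\sigma']$. Then $\mathcal Z\cap B$ is covered by disjoint admissible discs $B^i$ of radius $\sigma'$ centred in $\mathcal Z$.

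Let $E(B)=\max_\pm(\cQ_\pm-C_0\|f_\pm\|^2)$, computed with the centre and radius of $B$. Apply Lemma \ref{remez} to $4B$, and suppose $c_-\le c_+$. On the region between $2B$ and the discs $\frac12B^i$, the integral of $|f_-|^2$ is at most a constant times
\[
E'(B):=\int_{B\setminus\frac12B}\min(|f_+|,|f_-|)^2+\sigma^2N^2 .
\]
So $\cQ_-\le\sum_iE(B^i)+CE'(B)$ on $B$, and \eqref{switch} gives $E(B)\le\sum_iE(B^i)+CE'(B)$. Iterate, starting from $B_s$. Each generation has boundedly many discs, the radii decrease geometrically, the annuli $B\setminus\frac12B$ are disjoint, and $E(B)\to0$ with the radius.
\end{proof}

Apply this at the radius $r$ to the minor sign, move outwards by \eqref{eq:neck}, and change sign by \eqref{switch}. For $r\le s\le\rho$, and with $\gamma=0$ in the last two lines, we obtain
\begin{align}
\cQ_\pm(s)&\lesssim rh+\|\nabla v\|_s^2+s^2N^2,\label{Qa}\\
\cQ_\pm(\rho)&\lesssim r\ft+\|\nabla v\|_\rho^2+\rho^2\ft^2,\label{Qb}\\
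\cQ_\pm(\rho)&\lesssim r(h+\kappa N_m)+r^2N^2+\|f_\pm\|_\rho^2+\rho^2\ft^2.\label{Qc}
\end{align}
For \eqref{Qc}, the sign is changed at the radius $(r\kappa/N_m)^{1/2}$, truncated to $[r,\rho]$.

\subsection{The virial functional}
We rescale so that $r=1$, and take $2\le R\le\rho^{1/3}$. For a pole $\kk\in\S$, let $\kk^\top=\kk-(v\cdot\kk)v$, $\zeta=2\chi_R+s\chi_R'$, and
\[
V=\int\chi_R|x|^2e-\int\zeta\,(1-v\cdot\kk),\qquad\Theta=x\cdot\nabla v-\kk^\top .
\]
Let $w$ be the stereographic coordinate which vanishes at $\kk$. We call $w=p/z$ a \emph{bubble} and $w=p/\bar z$ an \emph{antibubble}, of size $|p|$. Both $V$ and $\Theta$ vanish on these maps. Using $x\cdot\nabla v=zf_++\bar zf_-$ and integrating by parts, we find
\begin{align}
\dot V&=-\int(\chi_R|x|^2\tau+\zeta\Theta)\cdot v_t+\int\zeta(v-\kk)\cdot\dot\kk,\label{V1}\\
-\int\zeta\tau\cdot\Theta&=2\int\frac{\zeta'}s\,\bar zf_-\cdot(zf_+-\kk^\top)+4\int\zeta(v\cdot\kk)|f_-|^2,\label{V2}\\
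4\int\zeta(v\cdot\kk)|f_-|^2&=\int\zeta\tau\cdot\kk^\top+2\int\frac{\zeta'}s\,\bar zf_-\cdot\kk^\top.\label{V3}
\end{align}

\begin{lemma}[coercivity]\label{coercive}
Let $g(y)=-\frac{1-y}{1+y}\log\frac{1-y}2$, and
\[
\mathcal B=\int g(v\cdot\kk)|x|^2\Delta\chi_R+\int s\chi_R'\,(1-v\cdot\kk).
\]
This functional vanishes on bubbles and antibubbles. If $N\le1/2$, then
\[
\frac12\int\chi_R|\Theta|^2\le V+\mathcal B+CR^CN|\log N| .
\]
\end{lemma}
\begin{proof}
The function $g_1=-2g'=\sum_{n\ge0}\frac1{n+2}(\frac{1+y}2)^n$ is at least $\frac12$. It satisfies
\[
(1-y^2)g_1=4g-2(1-y),\qquad((1-y^2)g')'=g_1-1 .
\]
With $y=v\cdot\kk$ we have
\begin{gather*}
g_1|\Theta|^2=g_1|x|^2(e+O(|\Phi|))+4x\cdot\nabla g+(1-y^2)g_1,\\
\Delta(g(y))=(g_1-1)e+O\big(g_1(|\Phi|+|\tau|)\big).
\end{gather*}
Hence $\int\chi_Rg_1|\Theta|^2=V+\mathcal B$, up to the terms in $\Phi$ and $\tau$. In particular $\mathcal B=0$ on bubbles. To bound these terms, replace $g$ by the $C^1$ function which vanishes at $1$, is affine on $[1-N,1]$ and has the same derivative elsewhere. Then $g_1\lesssim|\log N|$. The first identity for $g$ holds up to $O(N|\log N|)$, and the second becomes an inequality ``$\ge$'', which has the favourable sign.
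\end{proof}

Let now $\kk$ be the normalized mean of $v$ on $A_{R^2}$, and $N\le1$. Apply Cauchy's formula to $\partial v$, expanding the kernel to second order for the inner sources. We have $s\||\nabla v|^2\|_s\lesssim\kappa^2s^{-2}+\min(1,s^2N^2)$ up to tension terms, and \eqref{flux} bounds the residue. This yields a dipole $\mathfrak d$, that is, a harmonic function homogeneous of degree $-1$, such that
\begin{equation}\label{dipole}
v-\kk=\mathfrak d+O(\kappa R^{-3/2}+R^CN)\qquad\text{for }|x|\asymp R,
\end{equation}
uniformly and in $\dot H^1$. At every radius $s\in[R,\rho]$, the modes $e^{\pm i\theta}$ of $v$ agree with $\mathfrak d$ up to $O(R^{-1/2}s^{-1}+R^CsN)$.

\begin{lemma}\label{virial}
With this choice of $\kk$,
\begin{align}
|v-\kk|_{L^2(B_R)}&\lesssim R^{-2}+R^C(\kappa+N),\label{ghost}\\
\Big|\int\zeta\tau\cdot\Theta\Big|&\lesssim R^{-1/2}(h+\kappa N_m)+R^CN^2,\label{cons}\\
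|\Theta|^2_{L^2(B_{R/2})}&\lesssim|V|+R^{-1/3}+R^CN^{1/3}.\label{coer}
\end{align}
\end{lemma}
\begin{proof}
All three are trivial if $N\ge1/2$. So assume $N<1/2$, hence $h\lesssim N$, and let $f_-$ be minor. Lemma \ref{remez} with $\vartheta=R^{-4}$ bounds $|\nabla v|_{L^1(B_2)}$. Poincar\'e's inequality and \eqref{eq:neck} then give \eqref{ghost}.

Since $x\cdot\nabla\mathfrak d+\mathfrak d=0$, \eqref{dipole} gives $R^{-1}\|\Theta\|_R\lesssim\kappa R^{-3/2}+R^CN$. Moreover $zf_+-\kk^\top=\Theta-\bar zf_-$ and $\|f_-\|_R\lesssim m/R+RN_m$. By \eqref{product}, the first term of \eqref{V2} obeys \eqref{cons}.

If $\kappa^2\ge R^{C'}(h+N^2)$ with $C'$ large, then $m^2\lesssim N^2+R^{-C'}h$, and the second term obeys \eqref{cons} by Lemma \ref{quant} and \eqref{saving}. Otherwise we use \eqref{V3}. Its first term is $\lesssim h/R+R^C(h^{3/2}+N^2)$ by \eqref{ghost}, and its second term is $\lesssim(m/R+RN_m)(\kappa/R+R^2N)$. By \eqref{product} and Young's inequality, both obey \eqref{cons}.

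Finally, the normal and antiholomorphic parts of $\mathfrak d$ are $O(R^{-3/2}+R^CN^{1/2})$ on $A_R$. So $v$ is this close to a bubble there. As the gradient of $g(v\cdot\kk)$ in $v$ is $O(|w||\log|w||)$, we get $|\mathcal B|\lesssim R^{-1/2}\log R+R^CN^{1/3}$, and \eqref{coer} follows.
\end{proof}

In the original units, \eqref{V1} and \eqref{cons} give, along \eqref{forced},
\begin{equation}\label{Vdot}
|\dot V|\lesssim R^{-1/2}r(h+\kappa N_m)+R^Cr^2\big(N^2+\gamma+|\log r|^{1/2}\big).
\end{equation}
Here we used $|\dot\kk|\lesssim\|v_t\|_{R^2r}/(R^2r)$ and $\int|\zeta||v-\kk|\lesssim r^2\min(R+R^4rN,R^2)$.

\section{Proof of Theorem \ref{main}}\label{sec:proof}
We work on $\{T<\infty\}$. By \eqref{energy}, the measures $|f_\pm|^2\d x$ converge as $t\nearrow T$. Their limits have atoms $E_\pm$ at $0$, with $E_*=E_++E_->0$. For a small fixed $r_0$, put
\[
\ell(t)=\sup\{s\le r_0:\|\nabla v(t)\|_s^2\ge\epsilon_0/2\},\qquad\beta=\liminf_{t\nearrow T}\frac{\log\ell(t)}{\log(T-t)} .
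\]
By \eqref{energy}, local energies at scales $\gtrsim\sqrt\delta$ vary by $o(1)$ on $[T-\delta,T)$, so $\ell(t)=o(\sqrt{T-t})$. By \eqref{eq:neck}, $\ell$ does not vanish identically near $T$. The \emph{window $\delta$} is the set of times with $T-t\asymp\delta$, and $\langle\cdot\rangle$ is the quadratic mean over it. Since $-u$ also solves \eqref{SPDE}, we may exchange the signs $\pm$ at will.

\subsection{Step 1: the concentration rate}
\begin{proposition}\label{rate}
We have $E_*\in4\pi\mathbb N$ and $\beta\ge1$. There is $\kk\in\S$ such that, for $t\ge T-\delta$ and $|x|\le\sqrt\delta$ with $|x|\ge\delta^{1-o(1)}$,
\begin{equation}\label{eq:rate}
\int_{T-\delta}^T\int_{B_{\sqrt\delta}}|\tau|^2\la\delta,\qquad|x||\nabla v|+|v-\kk|\la\sqrt\delta+\delta/|x| .
\end{equation}
Suppose moreover that $\ell(t)\lesssim(|t-t_1|+\delta_1)^{\beta'}$ near $T$, where $t_1\le T$, $\delta_1\ge0$ and $1<\beta'\le3/2$. Then there is a matrix $\mathbf A(t_1)$ such that, uniformly in $t_1$ and $\delta_1$,
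\begin{equation}\label{outer}
|\nabla v-\mathbf A(t_1)|\la\delta^{\beta'-1}\qquad\text{for }\delta\ge\delta_1,\quad|x|\asymp\sqrt\delta,\quad|t-t_1|\lesssim\delta .
\end{equation}
\end{proposition}
\begin{proof}
\stp{Decay.} Let $I_\rho=\{t<T:|t-t_1|<\rho^2\}$ and
\[
\mathcal G(\rho)=\int_{I_\rho}\int_{B_\rho}\big(|\tau|^2+\rho^{-4}|x|^2e\big).
\]
Assume either that $t_1=T$, or that $\rho^2\le T-t_1$ and $\ell\lesssim\rho^2$ on $I_\rho$. Given $\eta>0$, we claim that for some small $\vartheta$,
\begin{equation}\label{decay}
\mathcal G(\vartheta\rho)\le\vartheta^{2-\eta}\big(\mathcal G(\rho)+\rho^{2-\eta/2}\big)
\end{equation}
whenever $\rho$ and $\mathcal G(\rho)$ are small enough. Consider a sequence along which $g^2:=\mathcal G(\rho)+\rho^{2-\eta/2}\to0$, and rescale to $\rho=1$. The forcing is then $o(g)$. Let $\mathcal I_s=\int\chi_s|x|^2e$. Since $\partial_z^2|x|^2=0$, \eqref{energy} gives
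\begin{equation}\label{Ivar}
\osc\mathcal I_s\lesssim s^2g^2+\int\|\nabla v\|_s^2\d t+o(g^2).
\end{equation}
So $\mathcal I_{1/2}\lesssim g^2$ and $\ell\lesssim g$ at all times. Away from $x=0$, a subsequence of $(v-\mathrm{const})/g$ converges in $W^{2,1}_2$ to a caloric function $v_\infty$. Both $\partial_tv_\infty$ and $|x|\nabla v_\infty$ are in $L^2$, and the flux of $v_\infty$ at the origin vanishes by \eqref{flux}. Thus $v_\infty$ has neither a pole nor a logarithm, and it is smooth. The right side of \eqref{Ivar} is therefore $\lesssim(s^2+o(1))g^2$.

Also $\inf_t\mathcal I_s\lesssim(s^2+o(1))g^2$. If $t_1<T$, this follows from \eqref{eq:neck} and the bound on $\ell$. If $t_1=T$, then \eqref{Qb} and \eqref{energy} show that $E_*+\int\chi_{1/4}e(T)$ is within $Cg^2$ of $4\pi\mathbb Z$. The integral tends to zero. So $E_*\in4\pi\mathbb N$ and the integral is $O(g^2)$, which gives the bound as $t\nearrow T$.

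Hence $\ell=o(g)$. Now \eqref{Qb} at the radius $s$ and \eqref{energy} bound the dissipation in $B_{s/2}\times I_{1/2}$ by $C(s+o(1))g^2$. If $t_1=T$, we use here that $\lim\int\chi_se\ge E_*$. Letting $s\to0$, we get $\limsup\mathcal G(\vartheta)/g^2\lesssim\vartheta^2$, which proves \eqref{decay}.

For $t_1=T$ we know that $\mathcal G(\rho)\to0$. Iterating gives $\mathcal G(\sqrt\delta)\la\delta$. Together with \eqref{Ivar} and parabolic regularity, this proves $\beta\ge1$ and \eqref{eq:rate}. For $t_1<T$ we continue the iteration from $\rho^2=T-t_1$ down to $\delta_1$.

\stp{Proof of \eqref{outer}.} Write Duhamel's formula for $\nabla v$, with source $v|\nabla v|^2+F$. Split the source into dyadic shells $|x|^2+|t-t_1|\asymp d$, the innermost piece being a full cylinder with $d\asymp\delta$. On a shell let $s=d^{\beta'-1/2}$. By Lemma \ref{neck}, in time average,
\[
\Big|\int\chi_sv|\nabla v|^2\Big|+d^{-1/2}\int_{B_s}|x|e+\int_{s/2<|x|<\sqrt d}(e+|F|)\la d^{\beta'-1/2}.
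\]
So the shell contributes $\la d^{\beta'-1}$ to the gradient. For $d\gg\delta$, this contribution varies by a fraction $O(\sqrt{\delta/d})$ of that bound over the region considered. Near the point $(x,t)$ itself the source is $\la1$. Summing gives \eqref{outer}.
\end{proof}

When $\beta>1$, let $\mathbf A_\pm$ be the two components of $\mathbf A=\mathbf A(T)$. By \eqref{outer}, $\mathbf A(t_1)\to\mathbf A$ as $t_1\to T$ and $\delta_1\to0$.

\begin{corollary}\label{kinetic}
Suppose that $\beta=1$, or that one of $\mathbf A_\pm$ vanishes. Let $\bar\beta=\min(\beta,3/2)$. Then {\rm(S)} holds on $[T-\delta,T)$ with $\rho=\sqrt\delta$ and $r=\delta^{\bar\beta-o(1)}$, and
\[
\int_{T-\delta}^T\ft^2\la\delta^{2\bar\beta-1},\qquad\kappa N_m\la\ft+\delta^{\bar\beta-1},\qquad|x||\nabla v|+|v-\kk|\la\sqrt\delta+\frac r{|x|}\quad(r\le|x|\le\rho).
\]
\end{corollary}
\begin{proof}
We may assume $\beta>1$ and $\mathbf A_-=0$. If the minor component of $\mathbf A$ vanishes, the second bound follows from \eqref{outer}. If not, it follows from Lemma \ref{response}, or trivially when $\ft\sqrt{|\log\delta|}\gtrsim1$.

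Let $D(\delta)=\int_{T-\delta}^T\int_{B_{\eta\sqrt\delta}}|\tau|^2$. Apply \eqref{Qc} at the radius $\eta\sqrt\delta$. It shows that $E_-\in4\pi\mathbb Z$, and the second identity in \eqref{energy} then gives
\[
D(\delta/4)\le C\eta^2D(4\delta)+\delta^{\bar\beta-1/2-o(1)}D(4\delta)^{1/2}+\delta^{2\bar\beta-1-o(1)}.
\]
For small $\eta$, iteration proves the first bound. The third follows by averaging \eqref{eq:neck} over a time $|x|^2$ and using parabolic regularity.
\end{proof}

\subsection{Step 2: fast concentration forces a degenerate gradient}
\begin{proposition}\label{degenerate}
Almost surely, if $\beta>1$ then $\mathbf A_+=0$ or $\mathbf A_-=0$.
\end{proposition}
\begin{proof}
Assume that $\beta>1$ and $\mathbf A_\pm\ne0$. Here $\ell$ may decay arbitrarily fast, so we keep track of all factors $|\log\ell|$.

\stp{Choice of a time scale.} Fix $1<\beta'<\min(\beta,3/2)$. Let $g_\delta(\sigma)=\sigma^{\beta'}$ for $\sigma\ge\delta$, and $g_\delta(\sigma)=\delta^{\beta'}e^{\beta'(\sigma/\delta-1)}$ for $\sigma\le\delta$. Let $t_1\le T$ be the least time such that $\ell(t)\le g_\delta(t_1-t)$ on a fixed small neighbourhood of $T$. Choose $t_0$ with $\ell(t_0)\ge\frac12g_\delta(t_1-t_0)$. As $\delta\to0$ we have $t_1\to T$, and also $t_0\to T$ because $\beta'<\beta$. Replacing $\delta$ by $\max(\delta,t_1-t_0)$, we may assume $t_0\ge t_1-\delta$.

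Cover $[t_1-\delta|\log\delta|,T)$ by consecutive dyadic intervals $J_j$ of length $\asymp\delta$, and let $r_j=C\sup_{J_j}g_\delta(t_1-\cdot)$. Then
\[
r_j\le\delta^{1+c},\qquad r_{j+1}\asymp r_j,\qquad|\log r_j|=o(1/\delta).
\]
Let $\rho=\sqrt{\eta\delta}$, with $\eta$ a small constant, rounded to a dyadic number.

\stp{A comparison solution.} Let $B$ be a disc of radius $\rho$, centred at the point closest to the origin in a fixed grid of mesh $\asymp\delta^2$. Let $\tilde u$ solve \eqref{SPDE} in $B$, with $\tilde u=u$ on $\partial B$. At the initial time, we take for $\tilde u$ the harmonic extension of the boundary values, glued to $u$ near $\partial B$ and projected onto $\S$. For each choice of the disc and initial time, $\tilde u$ is adapted.

At the scale $\rho$, equation \eqref{DS} is an $O(\rho)$ perturbation of the heat equation. By \eqref{outer}, the data are $o(1)$-close to an affine function on each $J_j$. Schauder estimates and the exponential decay of the Dirichlet semigroup show that $\tilde u$ exists up to $T$, with
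\[
|\nabla\tilde u|\lesssim1,\qquad|\nabla^2\tilde u|=o(1/\rho),\qquad|\nabla^k\tilde u|\lesssim\rho^{1-k}\ \text{ on }B_{\rho/2}.
\]
Put $d=u-\tilde u$, $\ft=|\tau_u-\tau_{\tilde u}|_{L^2(B)}$ and $\mathcal E=\frac12\int_B|\nabla d|^2-E_*$. Then $\mathcal E=o(1)$ and $\liminf_{t\nearrow T}\mathcal E\ge0$. It\^o's formula gives $\partial_t|d|^2=2d\cdot(\tau_u-\tau_{\tilde u})$, and
\begin{multline}\label{ito}
\d\mathcal E=\Big(-\ft^2+\int_B\big(|\nabla\tilde u|^2d\cdot\tau_u-|\nabla u|^2d\cdot\tau_{\tilde u}\big)+O(|d|_{L^2}^2)\Big)\d t\\
+\int_B\nabla d\cdot(d\times\nabla\d W).
\end{multline}

\stp{Estimates at fixed time.} On $J_j$, both $u$ and $v$ satisfy (S) with $r=r_j$, this $\ft$, and $\gamma=o(1/\rho)$. Moreover $1\lesssim N\lesssim1+\ft|\log r|^{1/2}$. Lemma \ref{response}, applied to both signs, gives
\begin{equation}\label{alt}
\kappa\lesssim\ft+r/\rho\qquad\text{or}\qquad\ft^2|\log r|\gtrsim1 .
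\end{equation}
Let $s=4(r^2+r\kappa)^{1/2}$, so that $s\le\rho r^c$ and $\|\nabla u\|_s\lesssim sN$. In both cases of \eqref{alt},
\begin{equation}\label{sN}
rh+s^2N^2\lesssim r\ft+r^2/\rho+o(\rho^2)\ft^2,\qquad s^2N\lesssim(r\ft+r^2)/\rho .
\end{equation}
We claim that
\begin{equation}\label{dout}
|\nabla d|_{L^2(B\setminus B_{s/2})}+\rho^{-1}|d|_{L^2(B\setminus B_{s/2})}\lesssim sN+\rho\ft .
\end{equation}
This is trivial unless $\rho\ft$ is small. In that case, multiply the equation for $\Delta d$ by $(1-\chi_{s/2})d$. By \eqref{eq:neck}, the nonlinear terms carry the small factor $\rho(1+\ft)$. The mean of $d$ on $A_s$ is at most $C\sqrt{\log(\rho/s)}$ times the left side of \eqref{dout}, and it multiplies a flux bounded by \eqref{flux}. The other cut-off terms are $O(s^2N^2)$. This proves \eqref{dout}.

We split all integrals with $\chi_s$. The distance in $L^1(B_s)$ between $u$ and its mean on $A_s$ is $O(r^2+s^3N)$. Integrating $\chi_s\nabla u\cdot\nabla\tilde u$ by parts and using \eqref{Qa}, \eqref{sN} and \eqref{dout}, we obtain
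\begin{equation}\label{Estat}
|\mathcal E|+|d|_{L^2}^2\lesssim\rho^2\ft^2+r^2/\rho^2 .
\end{equation}
In the inner part of the drift, write $|\nabla u|^2d\cdot\tau_{\tilde u}=(\tau_u-\Delta u)\cdot\tau_{\tilde u}$. Use \eqref{flux} for the constant $\tau_{\tilde u}(0)$, and integrate the rest by parts twice. Outside $B_{s/2}$ use \eqref{dout}. The drift in \eqref{ito} is then at most
\[
-\ft^2+C(\rho^{-2}s^2N^2+s\ft/\rho+\rho\ft^2)\le-\tfrac12\ft^2+Cr^2/\rho^4 .
\]
For the martingale, $\operatorname{div}(u\times\nabla u)=u\times\tau_u$ gives $|\int\chi_su\times\nabla u|+|\int\chi_s\nabla u|\lesssim s^2N$. Freezing $\tilde u$ and $\nabla\phi_l$ at $0$ costs $O(s^2)$. So the diffusion coefficient is at most a constant times
\[
s^2N+|d|_{L^2}(sN+\rho\ft)\lesssim(r/\rho+\rho|d|_{L^2})(\ft+r/\rho^2).
\]

\stp{The dissipation.} Let $D_j=\int_{J_j}\ft^2$ and $D=D_{j-1}+D_j+D_{j+1}$. On these three intervals $|d|_{L^2}\lesssim\sqrt D+r/\rho$, by \eqref{Estat} and the equation for $|d|^2$. The quadratic variation there is thus $q\lesssim(r^2/\delta+\delta D)(D+r^2/\delta)$.

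For each dyadic $\delta$ there are polynomially many choices of disc, initial time and interval, up to any fixed horizon. Apply the exponential martingale inequality at each dyadic level of $q$, and then the Borel--Cantelli lemma. Almost surely, for small $\delta$, all the martingale oscillations are $\lesssim(|\log\delta|(q+e^{-1/\delta}))^{1/2}$.

Integrate \eqref{ito} from a time in $J_{j-1}$ to a time in $J_{j+1}$, or to $T$, and average using \eqref{Estat}. We get
\[
D_j\le C\eta(D_{j-1}+D_j+D_{j+1})+C_\eta|\log\delta|\,r_j^2/\delta .
\]
For small $\eta$, the influence of the first interval decays faster than $r_j^2$. Hence $\int_{t_0-\delta}^T\ft^2\la r^2/\delta$, where from now on $r\asymp\ell(t_0)$ is fixed.

\stp{Conclusion.} Take $R=\delta^{-c}$ with $c$ small. By \eqref{alt}, $\kappa N_m\lesssim\ft+r/\rho+\ft^2|\log r|$. So \eqref{Vdot} shows that $V$ varies by $o(r^2)$ between $t_0-\delta$ and $\min(T,t_0+\delta|\log\delta|)$. Near the final time $V=o(r^2)$: this follows from \eqref{eq:rate} if that time is $T$, and from $\ell\lesssim\delta r$ and \eqref{eq:neck} otherwise.

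Let $t'\le t_0$ be the last time with $\ft^2\le r/\delta$. Then $\int_{t'}^{t_0}\ft=o(r)$, so by \eqref{energy} an annulus of radius $\asymp r$ carries energy $\gtrsim\epsilon_0$ at time $t'$. On the other hand, \eqref{alt} shows that $\kappa$ is smaller than a fixed power of $\delta$ at time $t'$. By \eqref{ghost}, the second term of $V$ is $o(r^2)$. So $V(t')\gtrsim r^2$, a contradiction.
\end{proof}

Corollary \ref{kinetic} therefore applies in all cases. Steps 3--5 are deterministic.

\subsection{Step 3: the equation for the dipole moment}
We now use the pole $\kk$ of Proposition \ref{rate}. Let $M=4(1+|w|^2)^{-2}$ and $Z=\bar\partial w$. Then \eqref{forced} becomes
\begin{equation}\label{chart}
w_t=4M^{-1}\partial(MZ)+O\Big(\frac{|w||Z|^2}{1+|w|^2}\Big)+F_w,
\end{equation}
where $F_w$ is $F$ in the chart. Let $P(s,t)=(zw)^0$, so that $P_s=2sZ^0$. We define:
\begin{itemize}
\item $p_0(t)$, a smooth average of $P$ over $s\asymp(T-t)^{0.95}$, cut off before some time close to $T$;
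\item $p(t)$, a smooth average of $p_0$ over $[t-(T-t)^{1.6},t]$;
\item $a^\delta(t)$, a smooth average of $P/s^2$ over $s\asymp\sqrt\delta$, computed for $\hat u$ in place of $v$;
\item $b(t)$, the $\bar\partial$-derivative of the linear map $x\mapsto x\cdot K(t)\kk$, read in the chart.
\end{itemize}

\begin{lemma}\label{repr}
There is $a_*\in\mathbb C$ such that, for $C\delta^{0.95}\le s\lesssim\sqrt\delta$ and in quadratic mean over the window $\delta$,
\begin{equation}\label{eq:repr}
P=s^2(a_*+b^\sharp)+\int_0^\infty e^{-s^2/4\sigma}\dot p_0(t-\sigma)\d\sigma+O(\delta^{1.9-o(1)}).
\end{equation}
For $t\ge T-\delta$ and $\delta^{1+c}\le\delta'\lesssim\delta$, we have pointwise
\begin{equation}\label{eq:a}
a^{\delta'}(t)=a_*+b(t)+\int_0^\infty\delta'^{-2}\cK_0(\sigma/\delta')\,p_0(t-\sigma)\d\sigma+O(\delta^{0.8}),
\end{equation}
where $\cK_0$ is real and bounded, and $\cK_0(\sigma)=\frac1{4\sigma^2}+O(\sigma^{-3})$ at infinity.
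\end{lemma}
\begin{proof}
For $s\gtrsim\delta^{0.95}$, \eqref{eq:neck}, \eqref{product} and \eqref{eq:rate} give $\int_{A_s}|\Phi|\la\delta N$, where $\langle N\rangle\la1$. Since $|\partial Z|\lesssim|\tau|+|w||\Phi|$, integrating inwards from $\sqrt\delta$ gives $|P_s|\la sN$. Consequently $\langle\dot p_0\rangle\la\delta^{\bar\beta-1}$.

The integral in \eqref{eq:repr}, divided by $z$, is caloric for $z\neq0$. In quadratic mean it differs from $p_0$ by $\la s^2$, with the corresponding bound on its $s$-derivative. Subtract it and $s^2b^\sharp$ from $P$, cut off for $s\lesssim(T-t)^{0.95}$ and for $s\ge r_0$, and divide by $z$. The result solves the heat equation with a source $\mathcal S$ in the mode $e^{-i\theta}$. This source consists of $O(|w||\Phi|)$, the error in \eqref{Fexp}, and cut-off terms. On the shell $|x|^2+T-t\asymp d$, it satisfies $\int|x||\mathcal S|\d x\la d^{1.9}$ in quadratic mean.

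In this mode, the heat kernel acting from $|x|\mathcal S$ to $P$ has a bounded time integral. So the shells $d\lesssim\delta$ contribute $\la\delta^{1.9}$. A shell $d\gg\delta$ contributes a constant multiple of $s^2$, of size $\la d^{0.9}s^2$, up to a fraction $O(\delta/d)$ of that size. This proves \eqref{eq:repr}. After averaging over $s\asymp\sqrt{\delta'}$ the kernel is bounded by $C/\delta'$, and passing from $v$ to $\hat u$ replaces $b^\sharp$ by $b$. This gives \eqref{eq:a}.
\end{proof}

\emph{Until the end of Step 5 we assume $\beta\le3/2$.} In the inner region we take $r=\delta^{\beta-o(1)}$ as the unit of length and $r^2$ as the unit of time. Let $\varepsilon=\delta^{2\beta-1}$ and $\nu=\ft+\varepsilon$. Up to factors $\delta^{o(1)}$, the window has length $1/\varepsilon$, the outer radius is $\rho=\varepsilon^{-1/2}$, and $\langle\nu\rangle=\varepsilon$. Every interval of length $\varepsilon^{-1/3}$ contains a \emph{good time}, at which $N\la\varepsilon^{2/3}$. Over such an interval $\int|v_t|_{L^2(B_\rho)}\d t\la\varepsilon^{1/3}$.

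Let $R=\delta^{-c}$, with $c$ small. Integrate \eqref{Vdot} up to $T$, where $V$ is negligible by \eqref{eq:rate}. This gives $|V|\la R^{-1/2}$. The moving pole is within $\la R^{-2}$ of $\kk$. So \eqref{coer} gives, with $\xi=R^{-1/6}$,
\begin{equation}\label{Hxi}
|\Theta|_{L^2(B_{R/2})}\la\xi\qquad\text{at all good times.}
\end{equation}
In the rest of this step, the estimates hold up to a factor $\lambda^{-C}$.

\begin{lemma}\label{structure}
Assume \eqref{Hxi}, with $\varepsilon^{0.3}\le\xi\le\delta^c$. Suppose that $\|\nabla v\|_\lambda^2\ge\epsilon_0/4$ at a good time $t'$, for some $\lambda\in[\xi^c,1]$. Then there is a bubble or an antibubble $U$, of size $\asymp\lambda$, such that
\begin{equation}\label{close}
|v-U|+|x||\nabla(v-U)|\la\xi/|x|\qquad\text{for }\xi\delta^{-o(1)}\le|x|\le R/4,\quad|t-t'|\lesssim\varepsilon^{-1/3}.
\end{equation}
\end{lemma}
\begin{proof}
We have $|x\cdot\nabla v|^2=|x|^2(e+O(|\Phi|))$. So for $|y|\gg\xi$, the disc of centre $y$ and radius $\eta|y|$ has energy $O(\eta^2)+o(1)$, and $v$ is bounded in $H^2$ at the scale $|y|$. By Lemma \ref{remez}, one of $f_\pm$, say $f_-$, is $\la\varepsilon^{2/3}$ on $A_\lambda$. There $s\partial_sv=\kk^\top$ and $\partial_\theta v=v\times\kk^\top$ up to $\la\xi$ in $L^2$. This says that $zw$ is within $\la\xi$ of a constant in $H^1$. The constant has size $\asymp\lambda$, because the annulus carries energy.

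Along rays, $|\partial_s(sw)|\lesssim|\Theta|$ where $|w|\lesssim1$, and $|\partial_s(1/sw)|\lesssim s^{-2}|\Theta|$ where $|w|\gtrsim1$. Integrate the first outwards and the second inwards. The conditions on $|w|$ propagate, since the $H^2$ bound turns closeness in $L^2$ into uniform closeness. We obtain $|v-U|_{L^2(B_{R/2})}\la\xi$.

This bound persists for $|t-t'|\lesssim\varepsilon^{-1/3}$. So does the smallness of the local energies, by \eqref{energy}. Parabolic regularity gives \eqref{close}.
\end{proof}

By \eqref{dipole}, $p/r$ is within $\la R^{-1/6}$ of the parameter of $U$ if $U$ is a bubble, and of $0$ if $U$ is an antibubble. If there is no $\lambda$ as in the lemma, then $|p|/r\la\xi^c$. This has two consequences. First, after possibly changing $u$ to $-u$, there are times
\begin{equation}\label{tstar}
t_*\nearrow T\qquad\text{with}\qquad|p(t_*)|=(T-t_*)^{\beta+o(1)}.
\end{equation}
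Second, for a small $c_2>0$, call $t$ \emph{active} if $|p(t)|\ge(T-t)^{\beta+c_2}$. At active times \eqref{close} holds with a bubble of size $\lambda\asymp|p|/r$.

Fix $\iota=\delta^{o(1)}$ tending to zero so fast that it beats all the factors $\delta^{-o(1)}$ met so far, and their powers. Put $r_1=\xi/\iota$ and $r_2=\sqrt\xi/\iota$. Any other bubbles lie in $B_{r_1}$. For $r_2\le s\le\iota\lambda$, apply Lemma \ref{response} with the radii $(r_1,s)$, and then \eqref{eq:neck}. This gives
\begin{equation}\label{inner}
\|f_-\|_{r_1}+\sup_{r_2\le s'\le s}\frac{\|f_-\|_{s'}}{s'}\la|\tau|_{L^2(B_{2s})}+\frac{\|f_-\|_s}s ,
\end{equation}
with no loss of a power of $\iota$. If the smallness condition of that lemma fails, \eqref{inner} is trivial. With \eqref{product} at the scale $\lambda$ and Corollary \ref{kinetic}, we deduce
\begin{equation}\label{fminus}
\|f_-\|_s\la s\nu\qquad\text{for }r_2\le s\le\rho .
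\end{equation}

\begin{proposition}\label{law}
Let $J$ be an interval of active times in the window $\delta$, and let $\delta^{1+c_2}\le\delta'\lesssim\delta$. In the original units, for $t',t\in J$,
\begin{equation}\label{eq:law}
\int_{t'}^t\cL\d p+\big[\cK*p\big]_{t'}^t=\int_{t'}^t\big(2a^{\delta'}+\cK_1*p\big)+O(\delta^q).
\end{equation}
Here $q>\beta$ does not depend on the small number $c_2$. The function $\cL$ and the kernels are \emph{real}, and
\[
\cK(\sigma)=\chi_{\delta'}(\sigma)\frac{e^{-s_0^2/4\sigma}}{2\sigma},\qquad|\cK_1(\sigma)|\lesssim\frac{\delta'}{(\delta'+\sigma)^3},\qquad\cL=\log\frac{s_0}{|p|}+O(1),
\]
where $s_0\asymp\delta^{0.95}$ and $\sigma>0$. The variation of $\cL$ over a time $\sigma$ is $\la\lambda^{-C}(\sigma/\delta)^{1/2}$.
\end{proposition}
\begin{proof}
Multiply \eqref{chart} by $\chi M/\bar z$, where $\chi=\chi_\rho-\chi_{2r_2}$, and integrate. The left side becomes $\int\chi s^{-2}M(zw)_t$, in which we replace $M$ by $M^0$. Let $\mu=(\log M)^\perp$ and $M_0=Me^{-\mu}$. Let $\tau^\perp$ be $\sqrt{M_0}$ times the part of the tension, in the chart, orthogonal to the mode $e^{-i\theta}$. In inner units, this replacement, the inner cut-off and the quadratic term cost
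\begin{equation}\label{err}
\la\ \xi\,\frac{\|f_-\|_{r_2}}{r_2}+\sum_{s\text{ dyadic}}\min(s^2,1)\sup_{A_s}|\mu|\,\|\tau^\perp\|_s+\nu^2 ,
\end{equation}
apart from negligible terms in $F$. By \eqref{close} and Corollary \ref{kinetic}, $\min(s^2,1)|\mu|\la\xi$. So \eqref{err} integrates over the window to $\la\xi\delta^\beta$ in the original units, to which we now return.

Write $P_t=\dot p_0+(P-p_0)_t$. In the integral containing $(P-p_0)_t$, discard the region $s<s_0$, and replace $M^0$ by $4$ for $s>s_0$. Integrate by parts in time, using \eqref{fminus} and $|M_t|\lesssim M|w||v_t|$. The error is $\la\delta N^2$, plus the time derivative of a quantity $\la\delta^{1.9}N$. The forcing is computed from \eqref{Fexp}, with an error $\la s_0$; its boundary term at $s=0$ is $2b$. With $\tilde P=P-s^2b^\sharp$ we obtain, up to these errors,
\[
\cL\dot p_0+\frac{\mathrm d}{\mathrm dt}\int_{s_0}^\infty\chi\tilde P\frac{\mathrm ds}s+\int_{s_0}^\infty\chi'\tilde P_s\frac{\mathrm ds}s=2b,\qquad\cL=\frac1{8\pi}\int\frac{\chi M^0}{s^2}\d x-\int_{s_0}^\infty\chi\frac{\mathrm ds}s .
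\]
Insert \eqref{eq:repr}. Its main part solves $\tilde P_t=s(\tilde P_s/s)_s$, so the two integrals add up to $-\tilde P_s/s$ at $s_0$. Hence, with errors of the same kind,
\[
\cL\dot p_0+\int_0^\infty\frac{e^{-s_0^2/4\sigma}}{2\sigma}\dot p_0(t-\sigma)\d\sigma=2(a_*+b).
\]
Integrate the part $\sigma\gtrsim\delta'$ by parts and use \eqref{eq:a}. The terms in $\sigma^{-2}$ cancel, which leaves $\cK_1$.

Finally, integrate in time and average over times $\asymp\delta^{1.6}$. The averaged errors are $\la\delta^{1.9}(\delta/\delta^{1.6})^{1/2}=\delta^{1.6}$. The commutators with the averaging are $\la\delta^{1.6}$ too, because $\langle\dot p_0\rangle\la\delta^{\beta-1}$ and $\langle\dot\cL\rangle\la1/\delta$.
\end{proof}

\subsection{Step 4: analysis of the reduced equation}
Since its coefficients are real, \eqref{eq:law} holds for each component $y=n\cdot p$, where $n$ is a unit vector in $\mathbb C\simeq\R^2$. Let $J$ have length $\lesssim\delta'$ and right endpoint $t_J$. Put
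\[
L=(\beta-\tfrac12)|\log\delta'|,\qquad X=\sup_J|n\cdot a^{\delta'}|,\qquad Y=\frac1{\delta'}\sum_{j\ge0}4^{-j}\sup_{[t_J-2^j\delta',t_J]}|y| .
\]
We shall use a modulus of continuity of the form
\begin{equation}\label{mod}
|y(t)-y(t')|\la(\sigma/\delta)^\alpha S\qquad\text{for }|t-t'|\le\sigma,\quad\sigma\ge s_0^2 .
\end{equation}
It holds with $\alpha=1/2$ and $S=\delta^\beta$.

\begin{lemma}\label{ode}
Let $\eta>0$. If $c_1$ is small, and $c_2$ is small compared with $\alpha^2c_1$, then for $t',t\in J$,
\[
\Big|y(t)-y(t')-\frac2L\int_{t'}^tn\cdot a^{\delta'}\Big|\le\eta\delta'(Y+X/L)+\delta^{\alpha^2c_1/4}S+\delta^{q-c_1}.
\]
\end{lemma}
\begin{proof}
Let $\sigma_1=\delta^{1+c_1}$ and $\sigma_2=\delta^{1+\alpha c_1/2}$. Replace the part $\sigma<\sigma_1$ of $\cK$ by a point mass at $0$, at the cost $\la\delta^{\alpha c_1}S$. The coefficient $\cL$ becomes $L(1+O(c_1))$, and the remaining kernel $\cK_2$ has mass $O(c_1L)$. The difference quotient $y'(t)=(y(t)-y(t-\sigma_2))/\sigma_2$ satisfies
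\[
L(1+O(c_1))y'+\cK_2*y'=\frac2{\sigma_2}\int_{t-\sigma_2}^tn\cdot a^{\delta'}+O(Y)+\text{error}.
\]
By \eqref{mod} and the bound on the variation of $\cL$, the error has $L^1$ norm $\la\delta^{\alpha^2c_1/2-Cc_2}S+\delta^{q-c_1/2}$. At distance $\sigma$ from the left end of $J$, earlier times contribute $\lesssim\delta'Y/(\sigma+\sigma_1)$ to $\cK_2*y'$. This has integral $O(c_1L\delta'Y)$. So $\int_J|y'|\lesssim\delta'(X/L+c_1Y)$, up to the error. Inserting this bound and integrating gives the claim.
\end{proof}

We iterate this towards a \emph{terminal time} $T'$ of one of two kinds. Either $T'=T$, or we start from a time $t_*=T-\delta_*$ with $|p(t_*)|\ge\delta_*^{\beta+c_4}$, and $T'$ is the first later time at which $|p|=\delta_*^{\beta+c_2/2}$. Here $c_4\ll c_3\ll c_2$. In the second case $[t_*,T']$ is active, and $T'-t_*\ge\delta_*^{1+3c_4}$ by \eqref{mod}.

Let $\delta_i=2^{-i}$, $I_i=[T'-\delta_i,T'-\delta_{i+1}]$ and $L_i=(\beta-\frac12)|\log\delta_i|$. For a sequence $(g_i)$ put $g_i^*=\sup_j2^{-3|i-j|/4}g_j$. Let
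\[
q'=\beta+c_3/10,\qquad\omega_i=\osc_{I_i}b+\delta_i^{q'-1}.
\]

\begin{lemma}\label{scales}
Let $i$ be large, and assume $\delta_i\ge\delta_*^{1+c_3/10}$ in the second case. Let $t$ be in $I_i$ or in a neighbouring interval, and put $\Gamma=|n\cdot a^{\delta_i}(t)|+\omega_i^*$. For $j\ge i$ in the same range and $T'-t'\asymp\delta_j$,
\begin{equation}\label{aeq}
\big|n\cdot\big(a^{\delta_j}(t')-a^{\delta_i}(t)-b(t')+b(t)\big)\big|\lesssim2^{3(j-i)/4}\,\Gamma/i+\delta_i^{q'-1}.
\end{equation}
If $[t,T')$ is active, then
\begin{equation}\label{peq}
\Big|n\cdot\Big(\frac{L_i}2p(t)+(T'-t)a^{\delta_i}(t)+\int_t^{T'}(b(t')-b(t))\d t'\Big)\Big|\lesssim\eta\delta_i\Gamma+\delta_i^{q'}.
\end{equation}
The implicit constants are absolute.
\end{lemma}
\begin{proof}
Let $X_j=\sup_{I_j}|n\cdot a^{\delta_j}|$, $Y_j=\delta_j^{-1}\sup_{I_j}|y|$ and $\bar Y_j=\sum_{k\le j}2^{k-j}Y_k$. Take differences in \eqref{eq:a}. The terms in $\sigma^{-2}$ cancel, and replacing $p_0$ by $p$ costs $O(\delta_j^{0.55})$. So on $I_j\cup I_{j+1}$, and between the two scales, $n\cdot(a-b)$ oscillates by $\lesssim\bar Y_{j+1}+\delta_j^{0.55}$.

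To bound the increment of $y$ between two times of $I_k$, apply Lemma \ref{ode} up to the first inactive time and from the last one. Summing over $k\ge j$,
\[
Y_j\lesssim\sum_{k\ge j}2^{j-k}\Big(\frac{X_k+\omega_k}k+\eta\bar Y_k\Big).
\]
Two end effects must be included in $\omega$. The early times add a constant to $\omega_{i_0}$, for a large fixed $i_0$. In the second case we stop at $\delta_{i_1}\asymp\delta_*^{1+c_3}$ and bound $y$ on $[T'-\delta_{i_1},T']$ by \eqref{mod}; this adds $\delta_*^{\beta-1-c_3/2-o(1)}$ to $\omega_{i_1}$. For $i$ in the stated range, both contribute less than $\delta_i^{q'-1}$ to $\omega_i^*$.

The kernels above decay faster than $2^{-3|i-j|/4}$. Hence $(jY_j)_i^*\lesssim X_i^*+\omega_i^*$ and $X_i^*\lesssim\Gamma+(jY_j)_i^*/i_0$, so both are $\lesssim\Gamma$. Summing the oscillations gives \eqref{aeq}. Summing Lemma \ref{ode} over $j\ge i$, with \eqref{aeq} and $L_i/L_j=1+O((j-i)/i)$, gives \eqref{peq}.
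\end{proof}

\begin{proposition}\label{dichotomy}
Either $\beta=1$ and $|p(t)|=(T-t)^{1+o(1)}$, or $\beta=3/2$ and, for $T'=T$,
\begin{equation}\label{asmall}
|a^{\delta_i}(t)|\lesssim\sum_{j\ge i}2^{(j-i)/8}\omega_j^*\qquad\text{for }T-t\asymp\delta_i .
\end{equation}
\end{proposition}
\begin{proof}
Take $T'=T$ and $a_i=a^{\delta_i}(T-\delta_i)$. By \eqref{aeq}, $|a_{i+1}-a_i|\lesssim|a_i|/i+\omega_i^*$. If $\beta>1$, the bubbles in \eqref{tstar} last for a time $\delta^{1+o(1)}$. So Corollary \ref{kinetic} forces $\mathbf A_-=0$, and $|a_i|\la\delta_i^{\beta-1}$. For $\beta=3/2$, iterating the recursion from $i=\infty$ gives \eqref{asmall}.

Let $\beta<3/2$, so that $\omega_i^*\lesssim\delta_i^{\beta-1+c}$. By \eqref{tstar} and the bound $iY_i\lesssim\Gamma$, we have $|a_i|\ge\delta_i^{\beta-1+o(1)}$ along a sequence. From such a large index on, the recursion gives $|a_j|\gtrsim j^{-C}$. Hence $\beta=1$.

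Now take a terminal time of the second kind. By the same recursion, $|a^{\delta_i}|\ge\delta_*^{o(1)}$ in the whole range of Lemma \ref{scales}. Then \eqref{peq}, with $n$ parallel to $a$, gives $|p(t)|\ge\delta_*^{o(1)}(T'-t)$ for $t\le t_*$, as long as $[t,T']$ is active. By continuity this holds back to $T-16\delta_*$. So $|p(t)|\ge(T-t)^{1+c_4}$ for $2\delta_*\le T-t\le16\delta_*$. Iterating backwards from the times \eqref{tstar}, this holds for all $t$ near $T$. Finally, $c_4$ is arbitrarily small.
\end{proof}

\subsection{Step 5: a sharper error when $\beta=1$}
For $\beta=3/2$ we already have $q'>3/2$, so the errors are smaller than the noise. We now obtain the same for $\beta=1$.

\begin{proposition}\label{sharp}
If $\beta=1$, then Lemma \ref{scales} holds for $T'=T$ with some $q'>3/2$.
\end{proposition}

All times are now active, $\lambda=\delta^{o(1)}$ and $\varepsilon=\delta$. We use inner units and assume \eqref{Hxi} in all windows. At the scale $s$, the function $Z$ solves a linear parabolic equation with bounded coefficients. Averaging \eqref{fminus} over a time $s^2$ therefore gives $|f_-|\la\varepsilon^{1/2}/s$ for $s\ge r_2$. By Cauchy's formula, \eqref{close} and parabolic regularity, there is $\tilde p(t)$ with
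\begin{equation}\label{far}
|w-\tilde p/z|+s|\nabla(w-\tilde p/z)|\la\xi s^{-2}+\varepsilon^{1/2}\qquad(1\le s\le\rho).
\end{equation}
Together with \eqref{close}, this gives
\begin{equation}\label{mu}
|\mu|+s|\nabla\mu|\la\xi s^{-2}+\varepsilon^{1/2}s^{-1}\qquad(r_2\le s\le\rho).
\end{equation}

We first show that the bubbles hidden in $B_{r_1}$ dissipate little energy. Let $r_3=r_2/\iota$, and fix a small $\eta>0$. Let $\varphi(s)$ equal $1$ for $s\le r_3$, equal $(r_3/s)^{4-\eta}$ for $r_3\le s\le\iota$, and be constant afterwards. Let $\psi=\chi_\rho\min(1,1/(\iota s))$. Put $\Psi=\sqrt{M_0}Z$, and let $\tau^0$ be the part of the tension complementary to $\tau^\perp$. Define
\[
\cD=\int_{B_{r_2}}|\tau|^2+\int_{s>r_2}\psi\Big(\varphi|\tau^0|^2+|\tau^\perp|^2+\frac{\varphi|\Psi^0|^2+|\Psi^\perp|^2}{s^2}\Big).
\]

\begin{lemma}\label{slow}
If $\xi\ge\varepsilon^{1/4}$, then $\langle\sqrt\cD\rangle\la\varepsilon\xi^{1-\eta}$.
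\end{lemma}
\begin{proof}
Differentiate $\mathcal F=\int\psi|f_-|^2-\int\psi(1-\varphi)|\Psi^0|^2$, using \eqref{energy} and $Z_t=\bar\partial w_t$. By \eqref{chart}, the mode $\Psi_n(s)e^{in\theta}$ of $\Psi$ produces the mode $n-1$ of the tension, with coefficient $2(\Psi_n'+k_n\Psi_n/s)$. This holds up to an error $O(|\nabla\mu||\Psi|+|w||\Psi|^2)$ in the tension. Here
\[
k_n=n+\tfrac12s(\log M_0)'=n+\frac{2\lambda^2}{\lambda^2+s^2}+o(1),
\]
where $\lambda$ is the exact size of $U$, and the term $o(1)$ is small in $L^1(\mathrm ds/s)$ as well. Let $H_n=\sqrt{\psi_n}\Psi_n$, with $\psi_0=\psi\varphi$ and $\psi_n=\psi$ for $n\ne0$. The main part of $-\dot{\mathcal F}$ is
\begin{equation}\label{form}
\frac12\int_{B_{r_2}}|\tau|^2+2\sum_n\int_{s>r_2}\Big(\Big|H_n'+\frac{k_n}sH_n\Big|^2-\big|(\log\sqrt{\psi_n})'\big|^2|H_n|^2\Big).
\end{equation}

We apply Hardy's inequality, integrating outwards where $k_n\ge0$ and inwards where $k_n\le0$. On $r_3<s<\iota$ we have $k_0=2+o(1)$, while $s|(\log\sqrt\varphi)'|=2-\eta/2$. For $s>1/\iota$ and $n\ne0$ we have $|k_n|\ge1-o(1)$, while $s|(\log\sqrt\psi)'|=1/2$ away from the outer cut-off. So the negative terms in these regions are absorbed. The remaining positive terms control $\int_{s>r_3}|H_n|^2/s^2$, with a logarithmic loss for $n=-2$, and only up to $s=\iota$ for $n=0$.

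The inner data at $r_2$ decay by a factor $r_2/r_3=\iota$ before reaching $r_3$. They are absorbed using \eqref{inner} with $s=r_3$, which also controls the region $r_2<s<r_3$. By \eqref{fminus}, the outer cut-off and the mode $0$ in $s>\iota$ contribute $\la(\rho^{-1}+\varphi(\iota))\nu^2\la\xi^{2-\eta}\nu^2$. Thus \eqref{form} is at least $\delta^{o(1)}\cD$, up to an error of this size, and the factor $\delta^{o(1)}$ involves no power of $\iota$.

Consider the other terms. Since $\mu$ has zero angular mean, those linear in $\mu$ contain a nonradial factor. By \eqref{mu} they are absorbed, because $|\mu|+s|\nabla\mu|\le\iota\sqrt\varphi$ for $s\le\iota$. For $s\ge\iota$, they and the terms quadratic in $\mu$ cost at most $\la\xi^2\nu^2$ after Young's inequality. The cubic terms, including the one from $\partial_tM_0$, are bounded by $\int\psi|w||v_t||f_-|^2$. On $A_s$ this is $\la\varepsilon^{1/2}s^{-2}\|f_-\|_s\|v_t\|_s$. It is absorbed for $s\le\iota$ and is $\la\varepsilon^{1/2}\nu^2$ beyond. The forcing contributes $\la\varepsilon^{7/4}\nu$. Hence
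\[
\dot{\mathcal F}\le-\delta^{o(1)}\cD+\delta^{-o(1)}\xi^{2-\eta}\nu^2 .
\]
By Lemma \ref{neck} with the radii $(r_1,r_3)$, $|\Phi|_{L^{2,\infty}(B_{r_1})}\la\sqrt\cD+\nu^2$. Lemma \ref{quant} at the radius $r_1$ then gives $|\mathcal F-E_-|\la\xi\sqrt\cD+\rho\nu^2$. Integrate the differential inequality against the square of a cut-off in time, and use $\varepsilon\rho\la\xi^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
\stp{Improving $\xi$.} Let $\xi\ge\varepsilon^{1/4}$, and consider $V$ with the fixed pole $\kk$. In the first term of \eqref{V2}, $zf_+-\kk^\top$ is represented by $\partial(zw)$. The radial mode of $MZ$ pairs only with $\partial P$, and $|\partial P|=s|Z^0|$. For the other modes we use \eqref{far} and $\|\Psi^\perp\|_R\la R^{3/2}\sqrt\cD$. For the second term of \eqref{V2} we use Lemma \ref{quant}, \eqref{saving} and \eqref{inner} at the radius $r_1$. Altogether,
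\[
|\dot V|\la R^{-1/2}\xi(\sqrt\cD+\xi\nu)+R^C\nu^2 .
\]
The functional $\mathcal B$ depends only on $v$ at $|x|\asymp R$ and vanishes on bubbles. Its linearization at a bubble sees only $P$, which is constant there up to $\la R^C\nu$. By \eqref{far}, $|\mathcal B|\la\xi^2R^{-2}+R^C\varepsilon^{2/3}$ at good times. The same bound holds for the change of $V$ when its cut-off is replaced by that of the next window.

Sum over all later windows, along which $V\to0$ in the original units. Then Lemmas \ref{slow} and \ref{coercive} give
\[
|\Theta|_{L^2(B_{R/2})}^2\la R^{-1/2}\xi^{2-\eta}+R^C\varepsilon^{2/3}.
\]
So \eqref{Hxi} holds with $R^{-1/5}\xi$ in place of $\xi$. After finitely many steps it holds with $\varepsilon^{1/4}$, and after one more with $\xi=\varepsilon^{1/4}R^{-1/5}$.

\stp{The error in \eqref{eq:law}.} Use this last $\xi$ in \eqref{err}, \eqref{inner} and \eqref{mu}, and use Lemma \ref{slow} with $\varepsilon^{1/4}$. Then \eqref{err} is $\la\xi\sqrt\cD+\nu^2$, and its integral over the window is $\la\varepsilon^{1/2-\eta}R^{-1/5}$. So \eqref{eq:law} holds with some $q>3/2$.

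\stp{The modulus of continuity.} We claim that \eqref{mod} holds with $\alpha=(q-3/2)/2$ and $S=\delta(X+Y)+\delta^{q-\alpha}$. Work on an interval $[t_0,t_0+\delta^{1+o(1)}]$ on which the variation of $\cL$ is at most $1$. Let $S'$ be the supremum of $|y(t)-y(t')|((t-t_0)/\sigma)^\alpha$ over $s_0^2\le\sigma\le t-t_0$ and $t-\sigma\le t'\le t$. The values $\sigma\ge(t-t_0)/4$ contribute $O(S)$. For the others, split $\cK$ at $\sigma$, and in the far part put the difference on the kernel. Then \eqref{eq:law} gives
\[
\Big(\cL(t)+\int_0^\sigma\cK\Big)|y(t)-y(t')|\lesssim(S'+S)\Big(\frac\sigma{t-t_0}\Big)^\alpha .
\]
Since $\cL\to\infty$, we get $S'\lesssim S$, which is the claim. In Lemma \ref{ode}, the part of $S$ containing $X$ and $Y$ is absorbed in the first error term, and the rest is $O(\delta^{3/2+c})$. The proof of Lemma \ref{scales} now gives $q'>3/2$.
\end{proof}

\subsection{Step 6: end of the proof}
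We may fix a time horizon, the various constants and exponents, and a rational ball whose closure contains the origin in its interior and no other concentration point. Indeed, there are only countably many choices.

\paragraph{Adapted approximations}
The quantities $a$, $b$ and $p$ depend on the blow-up point, so they are not adapted. Let $x_t$ be a measurably chosen maximum point of $|\nabla u(t)|$ in the ball. Then $|x_t|\le(T-t)^{1+c}$. For $\beta>1$ this follows from Corollary \ref{kinetic}. For $\beta=1$ it follows from \eqref{close}, because $|\nabla U|$ has a nondegenerate maximum at $0$.

Given $t$ and a scale $\delta$, use the centre $x_t$, the pole $\kk_t=u(t,x_t+\sqrt\delta)$, and the map $\cR(t,x_t)\cR(\cdot,x_t)^{-1}u$. With these, define $\hat a(t)$ like $a^\delta(t)$. Define $\hat p(t)$ as an average of $P$ over $s\asymp\delta^{0.95}$ and over $[t-\eta\delta,t]$. Both are $\mathcal F_t$-measurable; where undefined, we give all these objects fixed values. Let $\hat b_t(t')$ be the $\bar\partial$-derivative at $x_t$ of $\kk_t\times(W(t')-W(t))$, read in the chart. Given $\mathcal F_t$, it is a planar Brownian motion. Its variance is bounded above and below by \eqref{noise}.

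At the scales used below, and up to a common rotation of $\mathbb C$, the quantities $\hat a(t)$ and $\hat b_t(t')$ agree with $a^\delta(t)$ and $b(t')-b(t)$ within $O(\delta^{1/2+c})$. Indeed, the centre moves by $\delta^{1+c}$, the pole moves by $\la\sqrt{\max(\delta,T-t)}$, and freezing $\cR$ in the equation for $K$ costs $O(\delta^{0.9})$, uniformly in space. On active intervals, $\hat p$ agrees with the average of $p$ within $O(\delta^{3/2+c})$. Here $P$ is a contour integral of $w$, so the change of centre involves only $\bar\partial w$, and \eqref{fminus} applies. A small change $\alpha$ of the pole adds $\alpha+\bar\alpha w^2+O(|\alpha|^2|w|)$ to $w$, and the constant does not contribute.

\paragraph{A small-ball estimate}
For a deterministic time $T''$, let $G_i$ be $1$ plus $\delta_i^{-1/2}$ times the oscillation of $\nabla W$ in $C(\T)$ over $[T''-\delta_i,T''-\delta_{i+1}]$. Fix $k\ge1$, and let $i_j=i_0+jk$ and $t_j=T''-\delta_{i_j}$ for $0\le j\le J$. Put
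\[
\bar G_j=\max_{i_0\le i<i_J}2^{-\dist(i,[i_j,i_{j+1}])/8}\,G_i .
\]

\begin{lemma}\label{smallball}
For $j<J$, let $\Xi_j\in\R^d$ be $\mathcal F_{t_{j+1}}$-measurable, and Gaussian with covariance $\ge c\,\mathrm{id}$ given $\mathcal F_{t_j}$. For $0<\alpha<d$ and $\epsilon>0$,
\[
\mathbb P\Big(\prod_j|\Xi_j|\le\epsilon^J\prod_j\bar G_j\ \Big|\ \mathcal F_{t_0}\Big)\le(C_\alpha k^d\epsilon^\alpha)^J .
\]
\end{lemma}
\begin{proof}
We have $\sum_j\bar G_j^2\lesssim\sum_iG_i^2$. So for any small $c'>0$,
\[
\prod_j\bar G_j^\alpha\le(Ck^d)^J\exp\Big(\frac{c'}k\sum_iG_i^2\Big).
\]
By the inequalities of H\"older and Jensen and by Fernique's theorem, the conditional expectation of $|\Xi_j|^{-\alpha}\exp(\frac{c'}k\sum_{i_j\le i<i_{j+1}}G_i^2)$ given $\mathcal F_{t_j}$ is bounded independently of $k$. Multiply these bounds and apply Markov's inequality.
\end{proof}

We shall take $T''$ within $2^{-2k}\delta_{i_J}$ of the terminal time. As $q'>3/2$, both $\omega^*_{i}$ and the right side of \eqref{asmall} are then $\lesssim\delta_{i}^{1/2}\bar G_j$ for $i\in\{i_j,i_{j+1}\}$, except for the contribution of indices outside $[i_0,i_J)$. L\'evy's modulus gives $G_i^2\lesssim i$. So these indices change $\prod_j\bar G_j$ by a factor $e^{O(\log^2i_J)}$, which will be less than $2^J$.

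\paragraph{The case $\beta=1$}
At time $t_j$ choose a unit vector $n\perp\hat a(t_j)$, and set
\[
\Xi_j=\delta_{i_j}^{-3/2}\,n\cdot\Big(\frac{L_{i_j}}2\hat p(t_j)+\int_{t_j}^{t_{j+1}}(T''-t)\d\hat b_{t_j}(t)\Big).
\]
Take $\eta=2^{-2k}$. By Proposition \ref{sharp} and the choice of $n$, \eqref{peq} holds with $\Gamma\lesssim\omega_{i_j}^*$. By Lemma \ref{ode}, averaging $p$ over the time $\eta\delta_{i_j}$ makes an error of the same order as its right side. The noise after $t_{j+1}$ contributes $\lesssim\delta_{i_{j+1}}\omega^*_{i_{j+1}}$. So the event in Lemma \ref{smallball} occurs with $\epsilon=C2^{-3k/2}$, where $C$ depends only on the noise.

With $\alpha=3/4$ and $k$ large, this event has probability at most $2^{-17kJ/16}$. We need only $O(2^{kJ})$ deterministic values of $T''$. Fixing $i_0$ large and letting $J\to\infty$, we see that the case $\beta=1$ has probability zero.

\paragraph{The case $\beta=3/2$}
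Take $t_*$ from \eqref{tstar}, with $\delta_*\asymp2^{-i_*}$, and the associated terminal time $T'$ of the second kind. Let $T''$ be the point closest to $T'$ in a grid of mesh $\asymp2^{-(1+c_3/10)i_*}$.

Use the previous $\Xi_j$ on the range $(1+4c_4)i_*\le i\le(1+c_3/10)i_*$, where all times are active. The corresponding event occurs, and has conditional probability $\lesssim2^{-\frac{17}{16}(c_3/10-4c_4)i_*}$.

On the earlier range $i_0\le i\le i_*-O(1)$, take a step $k'$ and the planar variables
\[
\Xi_j'=\delta_{i_j}^{-1/2}\big(\hat a(t_j)+\hat b_{t_j}(t_{j+1})\big).
\]
By \eqref{aeq} and \eqref{asmall}, the event in Lemma \ref{smallball} occurs with $\epsilon=C2^{-k'/2}$, if $i_0$ is large. For $\alpha$ close to $2$ and $k'$ large, it has probability $\lesssim2^{-(1-c_4)i_*}$.

The two ranges are disjoint in time. After summing over $T''$, the probability that both events occur is $\lesssim2^{-(c_3/160-6c_4)i_*}$. This is summable when $c_4\ll c_3$, whereas \eqref{tstar} provides infinitely many $i_*$. By the Borel--Cantelli lemma, the case $\beta=3/2$ has probability zero.

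\paragraph{The case $\beta>3/2$}
By Proposition \ref{degenerate} we may assume $\mathbf A_-=0$. By \eqref{eq:neck}, $\langle p_0\rangle\lesssim\delta^{3/2+c}$. So \eqref{eq:a} gives $a^\delta(t)=b(t)-b(T)+O(\delta^{1/2+c})$ on $[T-\delta,T)$. Decreasing $c$, we have for small $\delta$ and $T-\delta\le t\le t'<T$,
\begin{equation}\label{polar}
\Big|\,|\hat a(t)+\hat b_t(t')|-|b(t')-b(T)|\,\Big|\le\delta^{1/2+c}.
\end{equation}
We adapt the polarity of points for planar Brownian motion to this situation. Put $\varrho_{n+1}=\varrho_n^{1+c}$ and $d_n=\varrho_n^{2-c}$, with $\varrho_0$ small. Then $d_n^{1/2+c}\ll\varrho_{n+1}$.

We build a tree of stopping times. The roots form a grid of mesh $d_0/2$. To a node $t$ of generation $n$ attach the Brownian motion $X_t=\hat a(t)+\hat b_t(\cdot)$, computed at the scale $d_n$. Its children are the successive times $t'\in[t,t+d_n]$, at least $d_{n+1}/2$ apart, at which $|X_t|=\varrho_{n+1}$. We keep a child only if $|X_{t'}(t')|\ge\varrho_{n+1}/2$.

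Call a node \emph{bad} if $|X_t|\le\varrho_{n+1}$ on a subinterval of $[t,t+d_n]$ of length $d_{n+1}/2$. This has conditional probability smaller than any power of $\varrho_n$. Suppose that a node is not bad and $t<T\le t+d_n$; for a root, require also $T-t\ge d_0/2$. By \eqref{polar}, $|X_t|<\varrho_{n+1}$ just before $T$. So the node has a child $t'$ with $t'<T\le t'+d_{n+1}$, and by \eqref{polar} again this child is kept. Thus, in the case at hand, the tree is infinite or contains a bad node.

Consider a node which is not a root, so that $X_t$ starts at distance at least $\varrho_n/2$ from $0$. The expected time spent by $X_t$ in $B_{\varrho_{n+1}}$ during $[t,t+2d_n]$ is at most $C_t\varrho_{n+1}^2(\log(\sqrt{d_n}/\varrho_n)+O(1))$, where $C_t$ is the inverse variance. Each child accounts for an expected time $C_t\varrho_{n+1}^2(\log(\sqrt{d_{n+1}}/\varrho_{n+1})+O(1))$. The expected number of children is therefore at most
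\[
\frac{\log(\sqrt{d_n}/\varrho_n)+O(1)}{\log(\sqrt{d_{n+1}}/\varrho_{n+1})+O(1)}=\frac{1+o(1)}{1+c}<1 .
\]
For a root, the same computation gives a bounded mean. So the tree has expected size $O(1/d_0)$. It is almost surely finite, and the probability that it contains a bad node tends to zero with $\varrho_0$. The case $\beta>3/2$ has probability zero.

By Propositions \ref{rate} and \ref{dichotomy} there is no other case. Hence $\mathbb P(T<\infty)=0$, and Theorem \ref{main} is proved.\hfill$\square$

\end{document}
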